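\documentclass[11pt,reqno]{amsart}

\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),leftmargin=*,itemsep=2pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\mathbb{T}^2}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Vh}{\mathcal{V}_h}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\en}[1]{\lvert #1\rvert_{1,h}}

\title[Convergence of the immersed boundary method]{Convergence of the Immersed Boundary Method\\ for a Moving Elastic String}
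\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The immersed boundary method couples an elastic structure to a viscous fluid through a regularized delta function whose width is tied to the mesh size $h$. We prove that the fully discrete method converges for a closed elastic string that moves in a two-dimensional Navier--Stokes or Stokes fluid. The result holds on every time interval on which the exact solution is smooth on both sides of the string. The marker spacing is $O(h)$, and the time step is at most a small multiple of $h$. The error is $O(h^{1/2})$ for the string in $H^1$ and for the velocity in $L^2$, with a logarithmic factor for the velocity in the Stokes case. At this order, an inverse estimate does not make the error of the tangent uniformly small. Instead, we bound the shape perturbation of the singular force by the $H^1$ norm of the displacement alone, using the maximal function to control its divided differences.
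\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the immersed boundary method of Peskin \cite{Peskin72,Peskin02}, an elastic structure is represented by a chain of markers, and the surrounding fluid by its values on a fixed Cartesian grid of mesh size $h$. A regularized delta function of width proportional to $h$ spreads the elastic force from the markers to the grid and interpolates the velocity from the grid to the markers. The grid never has to follow the structure, which has made the method a standard tool for fluid--structure interaction.

Our question is whether the method converges when the structure moves under its own elastic force. To our knowledge, this has remained open even for one closed string in two dimensions; see the discussions in \cite{Mori08,Tong21,MP25}. There are two obstacles. First, the exact velocity has a kink on the string, and the method smears it over a layer of width $h$. The consistency error in the energy norm is then of order $h^{1/2}$. An inverse estimate loses this whole factor, so the usual bootstrap cannot keep the polygon of the markers close to the string in $W^{1,\infty}$. Second, moving the kink by a distance $\ell$ changes the velocity gradient by $\ell^{1/2}$ in $L^2$. A direct comparison of the two velocities therefore does not lead to a Gronwall inequality.

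We consider a solution $(Y,v,p)$ on the two-dimensional torus in which the string $Y$ is smooth and embedded, and the velocity $v$ and the pressure $p$ are smooth on each side of it. The density may be positive or zero. The elastic law may be nonlinear, and stretched linear springs are included (Remark~\ref{rem:springs}). For a curve $X=Y+e$ and a length $\eps$ that dominates $\|e\|_{H^1}^2$, we prove the following.
\begin{enumerate}[label=(\roman*)]
\item There is a divergence-free comparison field whose kink follows $X$ at a distance of order $\eps$. Its Lipschitz constant is bounded uniformly, and the displacement enters its residual only through $\|e\|_{H^1}$ (Theorem~\ref{thm:shape}).
\item The variation of the comparison field in time is controlled by the $L^2$ norm of the variation of $e$ (Theorem~\ref{thm:time}).
\item The comparison field satisfies the discrete equations on $X$ up to $O(\eps^{1/2})$, although $X$ need not be embedded or have a controlled Lipschitz constant (Theorem~\ref{thm:cons}).
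\item The fully discrete method, with explicit elastic force and explicit convection, converges with the order $h^{1/2}$ on the whole time interval (Theorem~\ref{thm:main}).
\end{enumerate}
Statement (iv) is the main result, and (i)--(iii) are the steps of its proof. Computations show first order for the positions and the velocities. We do not prove this higher order, and we do not treat three dimensions.

One estimate in the proof parallels an argument of Eto \cite[(3.2) and Thm.~3.3]{Eto26}, who studied boundary element matrices on moving polygons. He writes the operators on a fixed parameter circle, where a displacement $e$ acts through its divided differences, and he bounds these by the maximal function of $e'$. Within a Lipschitz neighborhood of a smooth curve, the first variation is then controlled by $\|e'\|_{L^2}$, with no inverse estimate. We use the same maximal-function inequality in estimating the singular force of the fluid equation; no theorem of \cite{Eto26} is used. Our polygon is not known to lie in a Lipschitz neighborhood of the string, but its mollification at the scale $\eps$ does. We transport the kink to the mollified curve and shift it outwards by $\eps$. The markers then see only a fixed smooth velocity field, and this removes the effect of the grid on the tangent. The errors of this construction are of the size of the energy error itself, so that an energy estimate closes with $\eps=\lambda h\mathrm{e}^{\lambda t}$ for a large constant $\lambda$.

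Three further ingredients are borrowed. The energy is a relative energy in the sense of Dafermos \cite{Dafermos79}. Correcting a displaced kink by an auxiliary field, built from an interface error that is mollified at a scale set by the energy, is due to Fischer and Hensel \cite{FH20}, who used it for weak--strong uniqueness of two-phase flow. The extension of a displacement by mollification at the distance to the curve is the device of Dahlberg, Kenig and Stein \cite{Dahlberg86}.

Earlier error analysis of the method falls into two groups. In the first, the interface and the force are prescribed. Mori \cite{Mori08} proved convergence of the velocity for the stationary Stokes problem, Liu and Mori \cite{LM12,LM14} refined the pointwise and $L^p$ estimates, and Z.~Li \cite{Li15} treated elliptic interface problems. These results do not address the feedback of the position error into the force.

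In the second group, the structure moves. Energy stability was studied in \cite{NFGK07,BGH07}. Tong \cite{Tong21} proved convergence and error estimates for Stokes problems with a mollified delta function, which have no grid, no markers and no inertia. Milewski and Peskin \cite{MP25} proved convergence for an elastically bound particle in a Navier--Stokes fluid, where the mollification is part of the continuum model. The recent convergence proofs for parametric schemes \cite{BGV25,Rao26,YLi26} concern meshes that follow the interface.

\section{Setting}\label{sec:setting}

\subsection{Curves, grids and norms}
Let $\Tor=\R^2/\Z^2$ be the fluid domain and $\Sp=\R/\Z$ the parameter circle. Curves are maps $\Sp\to\R^2$, projected to $\Tor$ when a periodic function is evaluated on them, and a prime denotes $\partial_s$. The markers have the parameters $s_j=jk$, where $1/k$ is an integer. We identify a vector of marker values with its piecewise linear interpolant, and $I_k$ is the nodal interpolation. For $f\in H^1(\Sp)$, we have
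\begin{equation}\label{eq:Ik}
\|(I_kf)'\|_{L^2}\le\|f'\|_{L^2},\qquad\|I_kf-f\|_{L^2}\le k\|f'\|_{L^2}.
\end{equation}

The grid is $\Tor_h=h\Z^2/\Z^2$, where $1/h$ is an integer. We write $D_i^+$, $D_i^-$ and $D_i^0=\frac12(D_i^++D_i^-)$ for the forward, backward and centered difference quotients in the direction $\be_i$. Moreover, $D^0=(D_1^0,D_2^0)$, $\nabla_h=(D_1^+,D_2^+)$ and $\Delta_h=\sum_iD_i^-D_i^+$. For grid functions, let
\[
(\phi,\psi)_h=h^2\sum_{x\in\Tor_h}\phi(x)\cdot\psi(x),\qquad\|\phi\|_h^2=(\phi,\phi)_h,\qquad\en\phi=\|\nabla_h\phi\|_h ,
\]
and let $\|\phi\|_\infty$ be the maximum norm. Let $\Vh$ be the space of grid vector fields with mean zero and $D^0\cdot\phi=0$. Expansion in the discrete Fourier basis and the Cauchy--Schwarz inequality give, for $h\le\frac12$,
\begin{equation}\label{eq:poinc}
\|\phi\|_h\le C\en\phi,\qquad\|\phi\|_\infty\le C|\log h|^{1/2}\en\phi\qquad(\phi\in\Vh).
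\end{equation}

An \emph{average} is an operator
\[
Ag(x)=\int_{\R^2}\mathsf a(z)\,g(x+hz)\dd z\qquad(x\in\Tor_h),
\]
where $\mathsf a$ is bounded, compactly supported, independent of $h$, and has integral one. Let $m=\frac12\mathbf 1_{[-1,1]}$. For a vector field $g$, we define $\Pi g$ by applying to $g_1$ the average with the kernel $m\otimes(m*m)$, and to $g_2$ the average with the kernel $(m*m)\otimes m$. The operator $\Pi$ preserves means, and $D^0\cdot\Pi g=0$ if $\operatorname{div}g=0$ (Lemma~\ref{lem:grid}).

\subsection{The immersed boundary scheme}
Let $\varphi$ be an even Lipschitz function on $\R$ with compact support, such that
\begin{equation}\label{eq:moments}
\sum_{i\in\Z}\varphi(z-i)=1,\qquad\sum_{i\in\Z}(z-i)\,\varphi(z-i)=0\qquad(z\in\R).
\end{equation}
The four-point function of \cite{Peskin02} and the hat function are examples. Let $\delta_h$ be the periodization of $h^{-2}\varphi(y_1/h)\varphi(y_2/h)$. The interpolation and the convection operators are
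\[
J\phi(y)=h^2\sum_{x\in\Tor_h}\phi(x)\,\delta_h(x-y),\qquad B(u,\phi)=\frac12\sum_{i=1}^2\big(u_iD_i^0\phi+D_i^0(u_i\phi)\big).
\]
The operator $B(u,\cdot)$ is skew-symmetric. If $D^0\cdot u=0$, then
\begin{equation}\label{eq:B}
B(u,\phi)=\frac14\sum_{i,\pm}\big(u_i+u_i(\cdot\pm h\be_i)\big)D_i^\pm\phi ,
\end{equation}
and hence $\|B(u,\phi)\|_h\le C\min\big(\|u\|_\infty\en\phi,\ \|u\|_h\|\nabla_h\phi\|_\infty\big)$.

Let $\rho\ge0$ be the density, $\nu>0$ the viscosity and $G:\R^2\to\R^2$ the tension law. With the time step $\tau$ and $t_n=n\tau$, the scheme is
\begin{equation}\label{eq:scheme}
\begin{gathered}
F_j^n=\frac1k\Big[G\Big(\frac{X_{j+1}^n-X_j^n}k\Big)-G\Big(\frac{X_j^n-X_{j-1}^n}k\Big)\Big],\\
\rho\Big(\frac{u^{n+1}-u^n}\tau+B(u^n,u^n)\Big)-\nu\Delta_hu^{n+1}+D^0p^{n+1}=k\sum_jF_j^n\,\delta_h(\cdot-X_j^n),\\
D^0\cdot u^{n+1}=0,\qquad X_j^{n+1}=X_j^n+\tau\,Ju^{n+1}(X_j^n).
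\end{gathered}
\end{equation}
This is the spatial discretization of \cite{Peskin02} with first-order time stepping. The force and $B(u^n,u^n)$ have mean zero. Hence, the mean of $u^n$ is constant in $n$ if $\rho>0$, and we impose this property if $\rho=0$.

For a curve $X$, put $\J_X\phi=I_k[J\phi\circ X]$. Summation by parts gives, for all $\phi\in\Vh$,
\begin{equation}\label{eq:weak}
\rho\Big(\frac{u^{n+1}-u^n}\tau+B(u^n,u^n),\phi\Big)_h+\nu(\nabla_hu^{n+1},\nabla_h\phi)_h=-\int_\Sp G\big((X^n)'\big)\cdot(\J_{X^n}\phi)'\dd s ,
\end{equation}
and $X^{n+1}=X^n+\tau\J_{X^n}u^{n+1}$. The problem \eqref{eq:weak} is linear and coercive for $u^{n+1}-u^n\in\Vh$. Thus, $u^n$ and $X^n$ are uniquely defined for all $n$.

\subsection{The continuum problem}
With the force density $F=G(Y')'$, the equations are
\begin{equation}\label{eq:pde}
\begin{gathered}
\rho(\partial_tv+v\cdot\nabla v)-\nu\Delta v+\nabla p=\int_\Sp F(s,t)\,\delta\big(\cdot-Y(s,t)\big)\dd s,\\
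\operatorname{div}v=0,\qquad\partial_tY=v(Y,t).
\end{gathered}
\end{equation}
The mean of $v$ is constant in time; for $\rho=0$, this is a normalization. Put $\sigma_i=\nu\partial_iv-p\,\be_i-\rho v_iv$. For the solutions considered below, the momentum equation says that
\begin{equation}\label{eq:pdeweak}
\int_\Sp F\cdot\Phi(Y)\dd s=\int_{\Tor}\Big(\rho\,\partial_tv\cdot\Phi+\sum_i\sigma_i\cdot\partial_i\Phi\Big)\dd y
\end{equation}
at each time, for every Lipschitz vector field $\Phi$ on $\Tor$.

\subsection{The reference solution}

\begin{definition}[The hypotheses (H)]\label{def:H}
Let $(Y,v,p)$ solve \eqref{eq:pde} on $[0,T]$, and let $\mathcal Y=Y'(\Sp\times[0,T])$. Let $W:\R^2\to\R$ be the stored energy, and put
\[
W(a|b)=W(a)-W(b)-G(b)\cdot(a-b).
\]
\begin{enumerate}[label=(H\arabic*)]
\item The map $Y$ is smooth on $\Sp\times[0,T]$, $Y'\ne0$, and each $Y(\cdot,t)$ is injective as a map into $\Tor$. Its image is denoted by $\Gamma(t)$.
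\item The velocity $v$ is continuous on $\Tor\times[0,T]$. Both $v$ and $p$ are smooth in $(y,t)$ up to the moving curve $\Gamma(t)$ from each side.
\item Near $\mathcal Y$, the function $W$ is smooth and $G=\nabla W$. There are $c_W\in(0,\frac12]$ and $C_W$ such that, for all $a,a_1\in\R^2$ and $b\in\mathcal Y$,
\[
|G(a)|\le C_W(1+|a|),\qquad W(a|a_1)\le C_W|a-a_1|^2,\qquad W(a|b)\ge c_W|a-b|^2 .
\]
\end{enumerate}
\end{definition}

\begin{remark}[Linear springs]\label{rem:springs}
Let $W(a)=\frac\gamma2(|a|-L)^2$ with $\gamma>0$ and $L\ge0$, and let $G(a)=\gamma(a-La/|a|)$, $G(0)=0$. Then (H3) holds if $|Y'|>L$, in particular always if $L=0$. The upper bound follows from the concavity of $W(a)-\frac\gamma2|a|^2$. For the lower bound, $W$ lies above the convex function $\frac\gamma2(|a|-L)_+^2$. This function grows quadratically, and near $\mathcal Y$ it equals $W$ and has a positive definite Hessian.
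\end{remark}

We take (H1) and (H2) as hypotheses. For $\rho>0$, they include the compatibility of the initial velocity with the initial force. For well-posedness and regularity of the Stokes problem in the plane, see \cite{LT19,MRS19}.

\subsection{Neighborhoods of the reference curve}
Let $\mathbf n$ be the unit normal that points out of the disc bounded by $\Gamma(t)$. Fix $d_0\in(0,\frac18]$ such that $(s,d)\mapsto Y(s,t)+d\,\mathbf n(s,t)$ is a diffeomorphism from $\Sp\times(-3d_0,3d_0)$ onto an open subset of $\Tor$ for every $t$. We regard $s$ and $d$ as smooth functions of $(y,t)$ on this set; $d$ is the signed distance to $\Gamma(t)$. The \emph{tube} is the set $\{|d|\le2d_0\}$. Fix a smooth function $\chi(d)$, with values in $[0,1]$, that equals $1$ for $|d|\le d_0$ and is supported in $|d|<2d_0$. Functions supported in the tube are extended by zero.

We assume (H1)--(H3) and \eqref{eq:moments} from now on, and we fix $K\ge1$. Constants $C$ depend only on the reference solution, on $W$, $G$, $\rho$, $\nu$, $\varphi$ and $K$, and on the fixed auxiliary kernels and cutoffs. They are independent of $h$, $k$, $\tau$, $t$, and of the parameters $\eps$, $e$ and $\lambda$ introduced below.

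\section{Shape perturbation and convergence of the scheme}\label{sec:results}

We first construct the comparison field and then state the results. All proofs are in Appendix~\ref{sec:proofs}.

\subsection{The parameter circle}
The singular part of the velocity has an explicit stream function. We write $\nabla^\perp=(-\partial_2,\partial_1)$.

\begin{lemma}[The kink]\label{lem:kink}
There are a smooth divergence-free field $v_0$ and a smooth function $\alpha$ on $\Tor\times[0,T]$, the latter supported in $\{|d|<2d_0\}$, such that
\[
v=v_0+\nabla^\perp\kappa_0,\qquad\text{where}\quad\kappa_\eps=\alpha\,(d-\eps)_+^2 .
\]
In particular, $v_0(Y,t)=\partial_tY$.
\end{lemma}

Let $e\in H^1(\Sp;\R^2)$ be a displacement. As in \cite{Eto26}, we compare its divided differences with the maximal function $Mf(s)=\sup_{0<r\le1/2}\frac1{2r}\int_{s-r}^{s+r}|f|$. For real $s\ne s'$ with $|s-s'|\le\frac12$, we have
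\begin{equation}\label{eq:q}
q_e(s,s')=\frac{e(s)-e(s')}{s-s'},\qquad|q_e(s,s')|\le\min\big(2Me'(s),\ |s-s'|^{-1/2}\|e'\|_{L^2}\big).
\end{equation}
The Hardy--Littlewood theorem \cite[Ch.~I]{Stein70} states that $\|Mf\|_{L^2(\Sp)}\le C\|f\|_{L^2(\Sp)}$.

Fix a nonnegative $\omega\in C_c^\infty(-1,1)$ with integral one, and let $P_re(s)=\int\omega(z)\,e(s-rz)\dd z$. For $t\in[0,T]$ and $0<\eps\le d_0$, we extend $e$ to $\Tor$ by
\[
\eta_e=\chi(d)\,P_re(s),\qquad r=(d^2+\eps^2)^{1/2}.
\]

\begin{proposition}[Maximal-function bound of the extension]\label{prop:max}
In the tube, the function $\eta=\eta_e$ satisfies
\begin{align}
|\eta|+r|\nabla\eta|&\le C\,Me(s),\label{eq:eta0}\\
|\nabla\eta|+r|\nabla^2\eta|+|\partial_t\eta|+|\partial_\eps\eta|&\le C\min\big(Me'(s)+\|e\|_{L^\infty},\ \eps^{-1/2}\|e\|_{H^1}\big),\label{eq:eta1}
\end{align}
where the derivatives are taken with $e$ fixed. Moreover,
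\begin{equation}\label{eq:eta2}
|e(s)-P_\eps e(s)|\le C\eps\min\big(Me'(s),\ \eps^{-1/2}\|e'\|_{L^2}\big).
\end{equation}
\end{proposition}

In each minimum, the first entry will give bounds in $L^2$ that are linear in $\|e\|_{H^1}$. The second entry defines the neighborhood in which we work.

\begin{definition}[Admissible triples]\label{def:adm}
Using Proposition~\ref{prop:max}, fix $\vartheta\in(0,1]$ so small that $\|e\|_{H^1}^2\le\vartheta\eps$ implies
\[
\|\nabla\eta_e\|_{L^\infty}\le\tfrac12,\qquad\|e-P_\eps e\|_{L^\infty}\le\tfrac14\eps .
\]
A triple $(t,\eps,e)$ is \emph{admissible} if $t\in[0,T]$, $0<\eps\le d_0$ and $\|e\|_{H^1}^2\le\vartheta\eps$. For such a triple, we put
\begin{gather*}
X=Y(\cdot,t)+e,\qquad Z=Y(\cdot,t)+P_\eps e,\qquad\Psi=\mathrm{id}+\eta_e,\qquad\Theta=\Psi^{-1},\\
\tilde v=v_0+\nabla^\perp(\kappa_\eps\circ\Theta).
\end{gather*}
We call $\tilde v$ the \emph{comparison field}.
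\end{definition}

The map $\Psi$ is a smooth diffeomorphism of $\Tor$, both $\Psi$ and $\Theta$ are $2$-Lipschitz, and $\Psi\circ Y=Z$. The field $\tilde v$ is divergence-free and has the same mean as $v$. The admissible triples form a convex set.

\subsection{Shape perturbation in the weak norm}

\begin{theorem}[The comparison field]\label{thm:shape}
Let $(t,\eps,e)$ be admissible.
\begin{enumerate}
\item We have $\|\nabla\tilde v\|_{L^\infty}\le C$ and
\[
\|\tilde v-v\|_{L^\infty}\le C\big(\eps+\|e\|_{H^1}\big),\qquad\|\nabla\tilde v-(\nabla v)\circ\Theta\|_{L^2}\le C\big(\eps^{1/2}+\|e\|_{H^1}\big).
\]
\item We have $\tilde v=v_0$ at all points within the distance $\eps/4$ of $X(\Sp)$.
\item For every Lipschitz vector field $\Phi$ on $\Tor$,
\[
\Big|\int_\Sp F\cdot\Phi(Z)\dd s-\int_{\Tor}\Big(\rho\,\partial_tv\cdot\Phi+\sum_i(\sigma_i\circ\Theta)\cdot\partial_i\Phi\Big)\dd y\Big|\le C\|e\|_{H^1}\|\nabla\Phi\|_{L^2}.
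\]
\end{enumerate}
\end{theorem}

The force is a density on the parameter circle, so no arclength factor appears when it is moved from $Y$ to $Z$. In (a), the second derivatives of $\Theta$ are multiplied by $\nabla\kappa_\eps=O(r)$, and this is the combination controlled by \eqref{eq:eta1}.

\begin{theorem}[Variation in time]\label{thm:time}
Let $(t-\tau,\eps^-,e^-)$ and $(t,\eps,e)$ be admissible, with comparison fields $\tilde v^-$ and $\tilde v$, and let $0\le\eps-\eps^-\le\tau\eps^{1/2}$. Then
\[
\tilde v-\tilde v^-=v(t)-v(t-\tau)+\nabla^\perp(\zeta_1+\zeta_2)
\]
with $\zeta_1,\zeta_2\in H^1(\Tor)$ such that
\[
\|\zeta_1\|_{L^2}\le C\tau\eps^{1/2},\qquad\|\nabla\zeta_2\|_{L^2}\le C\|e-e^-\|_{L^2}.
\]
\end{theorem}

This theorem is needed only for $\rho>0$. The two norms differ on purpose. The increment of $e$ is as large as the trace of the velocity error, so it has to be paired with the $L^2$ norm of that error.

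\subsection{Consistency and convergence}

\begin{theorem}[Consistency on a perturbed curve]\label{thm:cons}
There is $\lambda_0\ge1$, depending only on $\varphi$, with the following property. Let $k\le Kh$, let $(t,\eps,e)$ be admissible with $\lambda_0h\le\eps\le h^{2/3}$, and let $V=\Pi\tilde v$. Then, for all $\phi\in\Vh$,
\begin{gather}
\|\J_X\phi\|_{L^2}\le C\en\phi,\qquad\|(\J_X\phi)'\|_{L^2}\le C\eps^{1/2}h^{-1}\en\phi,\label{eq:trace}\\
\|\J_XV-\partial_tY\|_{H^1}\le C\eps^{1/2},\label{eq:kin}
\end{gather}
and the residual
\[
\mathsf R(\phi)=\rho\big(\Pi\partial_tv+B(V,V),\phi\big)_h+\nu(\nabla_hV,\nabla_h\phi)_h-\int_\Sp F\cdot\J_X\phi\dd s
\]
satisfies
\begin{equation}\label{eq:res}
|\mathsf R(\phi)|\le C\eps^{1/2}\en\phi .
\end{equation}
\end{theorem}

The bound \eqref{eq:kin} is the reason for shifting the kink by $\eps$. If the kink met the support of the delta functions, the tangential derivative of the interpolation error could be of order one.

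\begin{theorem}[Convergence]\label{thm:main}
Assume \textup{(H1)--(H3)} and \eqref{eq:moments}, and let $K\ge1$. There are $h_0,c_0,C_T>0$ with the following property. Let
\[
h\le h_0,\qquad k\le Kh,\qquad\tau\le c_0h,
\]
and let $(X^n,u^n)$ solve \eqref{eq:scheme} with $X^0=I_kY(\cdot,0)$ and $u^0=\Pi v(\cdot,0)$. Then
\begin{gather*}
\max_{t_n\le T}\Big(\|X^n-Y(t_n)\|_{H^1(\Sp)}+\rho^{1/2}\|u^n-v(t_n)\|_h\Big)\le C_Th^{1/2},\\
\Big(\tau\sum_{0<t_n\le T}\|u^n-v(t_n)\|_\infty^2\Big)^{1/2}\le C_Th^{1/2}|\log h|^{1/2}.
\end{gather*}
\end{theorem}

In particular, the markers converge uniformly. The theorem requires no smallness of the solution or of $T$, and no lower bound on $k$ or $\tau$. The constants $h_0$, $c_0$ and $C_T$ depend on the solution and on $T$.

\appendix
\section{Proofs of the estimates}\label{sec:proofs}

\subsection{The kink and the maximal-function bounds}

\begin{proof}[Proof of Lemma~\ref{lem:kink}]
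The flux of $v$ through $\Gamma(t)$ vanishes, because $\Gamma(t)$ bounds a disc. Hence, $v=\nabla^\perp\psi$ on the annulus $\{|d|<3d_0\}$, where we normalize $\psi$ by $\psi(Y(0,t),t)=0$. By (H2), the function $\psi$ is $C^1$, and it is smooth in $(s,d,t)$ on each of the sets $\{d\le0\}$ and $\{d\ge0\}$.

Let $\psi^-$ be a smooth extension of $\psi|_{d\le0}$ to the annulus. The difference $\psi-\psi^-$ is $C^1$ and vanishes for $d\le0$. By Taylor's formula, it equals $d_+^2\alpha_0$ with a function $\alpha_0$ that is smooth on $\{d\ge0\}$, and we extend $\alpha_0$ smoothly to $d<0$. Put $\alpha=\chi\alpha_0$ and $v_0=v-\nabla^\perp\kappa_0$. This field is smooth away from $\Gamma(t)$, and it equals $\nabla^\perp\psi^-$ for $|d|<d_0$. Finally, $\nabla\kappa_0=0$ on $\Gamma(t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
In the tube, we have $\eps\le r<\frac12$. Let $l=i+j\in\{1,2\}$. Differentiating the kernel of $P_r$, we obtain
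\[
\partial_s^i\partial_r^jP_re(s)=r^{-l}\int\omega_{ij}(z)\,e(s-rz)\dd z ,
\]
where $\omega_{ij}$ is smooth and supported in $[-1,1]$. This is bounded by $Cr^{-l}Me(s)$, and $|P_re|\le CMe$. Since $P_r1=1$, the integral of $\omega_{ij}$ vanishes. We may therefore subtract $e(s)$ and get
\[
\partial_s^i\partial_r^jP_re(s)=-r^{1-l}\int z\,\omega_{ij}(z)\,q_e(s,s-rz)\dd z .
\]
By \eqref{eq:q}, this is bounded by $Cr^{1-l}\min\big(Me'(s),r^{-1/2}\|e'\|_{L^2}\big)$.

The functions $s$ and $d$ have bounded derivatives in the tube, and
\[
|\nabla r|+|\partial_tr|+|\partial_\eps r|+r|\nabla^2r|\le C .
\]
The terms in which all derivatives fall on $\chi$ are bounded by $CMe\le C\|e\|_{L^\infty}\le C\|e\|_{H^1}$. The chain rule now gives \eqref{eq:eta0} and \eqref{eq:eta1}. The bound \eqref{eq:eta2} follows from \eqref{eq:q} and
\[
e(s)-P_\eps e(s)=\eps\int z\,\omega(z)\,q_e(s,s-\eps z)\dd z .\qedhere
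\]
\end{proof}

\subsection{Shape perturbation of the velocity and of the force}
Let $(t,\eps,e)$ be admissible and $\eta=\eta_e$. By Proposition~\ref{prop:max} and the maximal theorem, the left side $\mathsf m$ of \eqref{eq:eta1} satisfies
\begin{equation}\label{eq:m}
\|\mathsf m\|_{L^\infty}\le C,\qquad\|\mathsf m\|_{L^2(\Tor)}+\|\eta\|_{L^\infty}+\|r\nabla\eta\|_{L^\infty}\le C\|e\|_{H^1}.
\end{equation}
We also have $\|\Theta-\mathrm{id}\|_{L^\infty}=\|\eta\|_{L^\infty}$. The formula for $\kappa_\eps$ gives
\begin{equation}\label{eq:kappa}
\begin{gathered}
|\nabla\kappa_\eps|\le Cr,\qquad|\nabla^2\kappa_\eps|+|\nabla\partial_t\kappa_\eps|+|\partial_\eps\kappa_\eps|\le C,\\
|\nabla(\kappa_\eps-\kappa_0)|+|\partial_t(\kappa_\eps-\kappa_0)|\le C\eps,\qquad\|\nabla^2(\kappa_\eps-\kappa_0)\|_{L^2}\le C\eps^{1/2}.
\end{gathered}
\end{equation}
For the last bound, note that the difference is $O(1)$ on the strip $\{0<d<\eps\}$ and $O(\eps)$ elsewhere. The functions $\nabla\kappa_0$ and $\partial_t\kappa_0$ are Lipschitz as well.

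\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Since $|\nabla\eta|\le\frac12$, we have
\[
|(D\Theta)\circ\Psi-I|\le C|\nabla\eta|,\qquad|(D^2\Theta)\circ\Psi|\le C|\nabla^2\eta| .
\]
The chain rule and \eqref{eq:kappa} give
\[
\big|\nabla(\kappa_\eps\circ\Theta)\circ\Psi-\nabla\kappa_\eps\big|\le Cr|\nabla\eta|,\qquad\big|\nabla^2(\kappa_\eps\circ\Theta)\circ\Psi-\nabla^2\kappa_\eps\big|\le C\mathsf m .
\]
The second inequality and \eqref{eq:m} bound $\nabla\tilde v$ in $L^\infty$. The first, together with \eqref{eq:m} and \eqref{eq:kappa}, shows that $\tilde v-v_0$ differs from $(\nabla^\perp\kappa_0)\circ\Theta$ by at most $C(\eps+\|e\|_{H^1})$. Since $\nabla\kappa_0$ is Lipschitz, the bound for $\tilde v-v$ follows. In the same way, we have
\[
\|\nabla^2(\kappa_\eps\circ\Theta)-(\nabla^2\kappa_0)\circ\Theta\|_{L^2}\le C\big(\eps^{1/2}+\|e\|_{H^1}\big),
\]
while $|\nabla v_0-(\nabla v_0)\circ\Theta|\le C\|e\|_{H^1}$. This proves (a).

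For (b), let $|y-X(s)|\le\eps/4$. Then $|y-Z(s)|\le\eps/2$, and so $|\Theta(y)-Y(s,t)|\le\eps$. Hence, $|d|\le\eps$ at $\Theta(y)$, and $\nabla\kappa_\eps$ vanishes there.

For (c), we apply \eqref{eq:pdeweak} to $\Phi\circ\Psi$. The left side becomes $\int F\cdot\Phi(Z)\dd s$. The maps $\mathrm{id}+\xi\eta$, $0\le\xi\le1$, are uniformly bi-Lipschitz, so
\[
\|\Phi\circ\Psi-\Phi\|_{L^2}\le C\|\eta\|_{L^\infty}\|\nabla\Phi\|_{L^2}.
\]
This handles the term with the bounded function $\partial_tv$. For the stress, a change of variables gives
\[
\int_{\Tor}\sigma_i\cdot\partial_i(\Phi\circ\Psi)-\int_{\Tor}(\sigma_i\circ\Theta)\cdot\partial_i\Phi=\int_{\Tor}\sigma_i\cdot\big((D\Phi)\circ\Psi\big)\big(\partial_i\Psi-\det(D\Psi)\,\be_i\big).
\]
Since $\sigma_i$ is bounded, the right side is at most $C\|\nabla\eta\|_{L^2}\|\nabla\Phi\|_{L^2}$ in absolute value. Now \eqref{eq:m} gives (c).
\end{proof}

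\begin{proof}[Proof of Theorem~\ref{thm:time}]
We join the two triples by a segment, parametrized by the time. All its points are admissible, and their second components are at most $\eps$. Let $\dot\eps=(\eps-\eps^-)/\tau$ and $\dot e=(e-e^-)/\tau$, so that $0\le\dot\eps\le\eps^{1/2}\le1$. In the following formula, all quantities are those of the current point of the segment.

We have $\tilde v-v=\nabla^\perp\zeta$ with $\zeta=\kappa_\eps\circ\Theta-\kappa_0$. The derivative of $\Psi$ along the segment is $\partial_t\eta+\dot\eps\,\partial_\eps\eta+\eta_{\dot e}$. Hence, the derivative of $\zeta$ is
\begin{multline*}
\underbrace{(\partial_t\kappa_\eps)\circ\Theta-\partial_t\kappa_0}_{=:\,T_1}
+\underbrace{\big[\dot\eps\,\partial_\eps\kappa_\eps-\nabla\kappa_\eps\cdot(D\Psi)^{-1}(\partial_t\eta+\dot\eps\,\partial_\eps\eta)\big]\circ\Theta}_{=:\,T_2}\\
-\underbrace{\big[\nabla\kappa_\eps\cdot(D\Psi)^{-1}\eta_{\dot e}\big]\circ\Theta}_{=:\,T_3}.
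\end{multline*}
By \eqref{eq:m} and \eqref{eq:kappa}, we have $|T_1|\le C\eps^{1/2}$ and $\|T_2\|_{L^2}\le C(\dot\eps+\|\mathsf m\|_{L^2})\le C\eps^{1/2}$. For $T_3$, we use \eqref{eq:kappa}, the bound $r|\nabla^2\eta|\le C$, and \eqref{eq:eta0} for $\dot e$. In the tube, they give
\[
|\nabla T_3|\circ\Psi\le C\big((1+r|\nabla^2\eta|)\,|\eta_{\dot e}|+r|\nabla\eta_{\dot e}|\big)\le C\,M\dot e(s),
\]
and the left side vanishes outside the tube. Thus, $\|\nabla T_3\|_{L^2}\le C\|\dot e\|_{L^2}$ by the maximal theorem. We let $\zeta_1$ and $\zeta_2$ be the time integrals of $T_1+T_2$ and of $-T_3$. Since $\zeta_2$ and $\zeta_1+\zeta_2$ lie in $H^1$, so does $\zeta_1$.
\end{proof}

\subsection{Averages on the grid}
Only finitely many averages occur below, so we let the constants depend on their kernels.

\begin{lemma}[Averages and interpolation]\label{lem:grid}
Let $A$ and $A'$ be averages.
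\begin{enumerate}
\item We have $\|Ag\|_h\le C\|g\|_{L^2}$. If $g$ is a component of $\partial_tv$, $\nabla v$ or $p$ at the time $t$, and if $\Theta$ is the identity or belongs to an admissible triple $(t,\eps,e)$, then
\[
\|(A-A')(g\circ\Theta)\|_h\le Ch^{1/2}.
\]
\item There are averages $A_0$, $A_1$ and $A_2$ such that, for $g\in L^2$ and grid functions $\phi$,
\[
\int_{\Tor}g\,J\phi=(A_0g,\phi)_h,\qquad\int_{\Tor}g\,\partial_iJ\phi=(A_ig,D_i^+\phi)_h .
\]
In particular, $\|J\phi\|_{H^1}\le C\en\phi$ for $\phi\in\Vh$. The Lipschitz constant $L_\phi(y)$ of $J\phi$ on the disc of radius $h$ around $y$ satisfies
\[
L_\phi(y)^2\le C\sum_{|x-y|\le Ch}|\nabla_h\phi(x)|^2 .
\]
\item For $g\in H^1$, the function $D_i^+Ag$ is an average of $\partial_ig$. The operator $\Pi$ preserves means, and $D^0\cdot\Pi g$ is an average of $\operatorname{div}g$. With the average $A_*$ of kernel $m\otimes m$, we have
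\[
\Pi\nabla^\perp\zeta=(-D_2^0A_*\zeta,\ D_1^0A_*\zeta)\qquad(\zeta\in H^1).
\]
\item For smooth $g$, we have $\|J\Pi g-g\|_{W^{1,\infty}}\le Ch\|g\|_{C^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (a) follows from the Cauchy--Schwarz inequality and the bounded overlap of the supports. Since both kernels have integral one, the same argument gives
\[
\|(A-A')f\|_h\le C\sup_{|z|\le Ch}\|f(\cdot+z)-f\|_{L^2}.
\]
For $f=g\circ\Theta$, the difference $f(y+z)-f(y)$ is bounded, and it is $O(h)$ unless $\Theta(y)$ lies within the distance $Ch$ of $\Gamma(t)$. The exceptional set has area at most $Ch$. This proves (a).

For (b), the first condition in \eqref{eq:moments} gives $\int\varphi=1$, so $A_0$ is the average with the kernel $\varphi\otimes\varphi$. Let $\beta(z)=\sum_{j\ge1}\varphi'(z-j)$. By the same condition, $\beta$ has compact support. It is bounded and satisfies $\varphi'(z)=\beta(z+1)-\beta(z)$. Multiplying this identity by $z$ and integrating, we find $\int\beta=1$. Summation by parts gives
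\[
\partial_1J\phi(y)=\sum_{x\in h\Z^2}D_1^+\phi(x)\,\beta\Big(\frac{y_1-x_1}h\Big)\varphi\Big(\frac{y_2-x_2}h\Big),
\]
and likewise for $\partial_2$. This proves the identities and the bound for $L_\phi$. The $H^1$ bound follows by duality from (a) and \eqref{eq:poinc}.

For (c), a difference quotient is the mean of the derivative over a segment. For $D_i^0$, taking this mean convolves the kernel with $m$ in the $i$-th variable. This gives the formula for $\Pi\nabla^\perp\zeta$, and it shows that $D^0\cdot\Pi g$ is the average of $\operatorname{div}g$ with the kernel $(m*m)\otimes(m*m)$. Means are preserved because the integer translates of $m$, and hence those of $m*m$, sum to one almost everywhere.

For (d), the kernels of $\Pi$ are even, so \eqref{eq:moments} shows that $J\Pi$ reproduces affine functions. Near a given point, we subtract the affine Taylor polynomial of $g$. The remainder is $O(h^2\|g\|_{C^2})$ within the distance $Ch$, and the kernel of $J$ has the Lipschitz constant $C/h$.
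\end{proof}

\subsection{Consistency}

\begin{proof}[Proof of Theorem~\ref{thm:cons}]
We choose $\lambda_0\ge1$ so that $J\Pi g(y)$ depends only on the values of $g$ within the distance $\lambda_0h/4$ of $y$. Let $\phi\in\Vh$ and $\Phi=J\phi$.

\emph{Traces.} Let $X_\xi=Z+\xi(X-Z)$ for $0\le\xi\le1$. For a grid point $x$, let $S_x$ be the set of all $s$ with $|X_\xi(s)-x|\le Ch$, with the constant of Lemma~\ref{lem:grid}(b) and the distance of $\Tor$. Recall that $|X-Z|\le\eps/4$ and $h\le\eps$. Hence, $Z(S_x)$ has diameter at most $C\eps$, and so does $Y(S_x)=\Theta(Z(S_x))$. By (H1), the measure of $S_x$ is at most $C\eps$. Consequently,
\[
\int_{S_x}\big(1+|X'|^2\big)\dd s\le C\eps+2\|e'\|_{L^2}^2\le C\eps .
\]
Multiplying by $|\nabla_h\phi(x)|^2$ and summing over $x$, we obtain from Lemma~\ref{lem:grid}(b) that
\begin{equation}\label{eq:L}
\int_\Sp L_\phi(X_\xi)^2\big(1+|X'|^2\big)\dd s\le C\eps h^{-2}\en\phi^2 .
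\end{equation}
With $\xi=1$, this bounds $(\Phi\circ X)'$ in $L^2$. Now \eqref{eq:Ik} and $k\le Kh$ give the second bound of \eqref{eq:trace} and
\begin{equation}\label{eq:quad}
\|\J_X\phi-\Phi\circ X\|_{L^2}\le C\eps^{1/2}\en\phi .
\end{equation}

Next, we have
\[
|\Phi(X)-\Phi(Z)|\le|X-Z|\int_0^1L_\phi(X_\xi)\dd\xi .
\]
By \eqref{eq:eta2} and the maximal theorem, $\|X-Z\|_{L^2}\le C\eps\|e'\|_{L^2}\le C\eps^{3/2}$. Using \eqref{eq:L} and $\eps^{3/2}\le h$, we get
\begin{equation}\label{eq:XZ}
\begin{aligned}
\|\Phi\circ X-\Phi\circ Z\|_{L^1}&\le C\eps^2h^{-1}\en\phi\le C\eps^{1/2}\en\phi,\\
\|\Phi\circ X-\Phi\circ Z\|_{L^2}&\le C\eps^{3/2}h^{-1}\en\phi\le C\en\phi .
\end{aligned}
\end{equation}
The trace theorem on the smooth curve $\Gamma(t)$ gives
\[
\|\Phi\circ Z\|_{L^2}\le C\|\Phi\circ\Psi\|_{H^1}\le C\en\phi .
\]
Together with \eqref{eq:quad} and \eqref{eq:XZ}, this proves the first bound of \eqref{eq:trace}.

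\emph{The kinematic equation.} By Theorem~\ref{thm:shape}(b) and the choice of $\lambda_0$, we have $JV\circ X=(J\Pi v_0)\circ X$. Since $\|X'\|_{L^2}\le C$, Lemma~\ref{lem:grid}(d) gives
\[
\|JV\circ X-v_0\circ X\|_{H^1}\le Ch .
\]
Moreover, $v_0\circ Y=\partial_tY$ and
\[
(v_0\circ X-v_0\circ Y)'=Dv_0(X)\,e'+\big(Dv_0(X)-Dv_0(Y)\big)Y',
\]
so that $\|v_0\circ X-\partial_tY\|_{H^1}\le C\|e\|_{H^1}\le C\eps^{1/2}$. We apply $I_k$, which is bounded on $H^1$ by \eqref{eq:Ik}, and we use $\|I_k\partial_tY-\partial_tY\|_{H^1}\le Ck$. This proves \eqref{eq:kin}.

\emph{The momentum equation.} We write $\simeq$ for equality up to an error of at most $C\eps^{1/2}\en\phi$. By \eqref{eq:quad}, \eqref{eq:XZ}, Theorem~\ref{thm:shape}(c) and Lemma~\ref{lem:grid}(b),
\[
\int_\Sp F\cdot\J_X\phi\dd s\simeq\int_\Sp F\cdot\Phi(Z)\dd s\simeq\rho(A_0\partial_tv,\phi)_h+\sum_i\big(A_i(\sigma_i\circ\Theta),D_i^+\phi\big)_h .
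\]
We insert the definition of $\sigma_i$ and compare the resulting four terms with those of $\mathsf R$.

For the time derivative, Lemma~\ref{lem:grid}(a) and \eqref{eq:poinc} give $(A_0\partial_tv,\phi)_h\simeq(\Pi\partial_tv,\phi)_h$.

For the viscous term, each component of $D_i^+V$ is an average of the corresponding component of $\partial_i\tilde v$, by Lemma~\ref{lem:grid}(c). Theorem~\ref{thm:shape}(a) allows us to replace $\partial_i\tilde v$ by $(\partial_iv)\circ\Theta$, and Lemma~\ref{lem:grid}(a) allows us to change the average. Hence,
\[
\sum_i\big(A_i((\partial_iv)\circ\Theta),D_i^+\phi\big)_h\simeq(\nabla_hV,\nabla_h\phi)_h .
\]

For the pressure, let $\tilde p=p\circ\Theta$. Since $D^0\cdot\phi=0$, we have
\[
0=(A_0\tilde p,D^0\cdot\phi)_h=\sum_i\Big(\tfrac12\big(A_0\tilde p+A_0\tilde p(\cdot+h\be_i)\big),D_i^+\phi_i\Big)_h .
\]
The first entry of each pairing is an average of $\tilde p$. Thus, Lemma~\ref{lem:grid}(a) gives $\sum_i(A_i\tilde p,D_i^+\phi_i)_h\simeq0$.

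For the convection, recall that $v$ is Lipschitz. By Theorem~\ref{thm:shape}(a) and \eqref{eq:m}, we have at every grid point
\[
|V-v|+\big|A_i((v_iv)\circ\Theta)-v_iv\big|\le C\eps^{1/2}.
\]
We use the skew-symmetry of $B(V,\cdot)$, the formula \eqref{eq:B}, and the fact that $D_i^-\phi$ is a translate of $D_i^+\phi$. They give
\[
(B(V,V),\phi)_h=-(V,B(V,\phi))_h\simeq-\sum_i(v_iv,D_i^+\phi)_h\simeq-\sum_i\big(A_i((v_iv)\circ\Theta),D_i^+\phi\big)_h .
\]
The four comparisons together give \eqref{eq:res}.
\end{proof}

\subsection{The energy estimate}

\begin{lemma}[One step of the relative elastic energy]\label{lem:elastic}
Let $a,a_+\in\R^2$, and let $b,b_+\in\mathcal Y$ with $|b_+-b|\le C\tau$, where $\tau\le1$. Put $g=a-b$ and $g_+=a_+-b_+$. Then $|G(a)-G(b)|\le C|g|$, and
\[
W(a_+|b_+)-W(a|b)\le\big(G(a)-G(b)\big)\cdot(g_+-g)+C\big(\tau|g|^2+|g_+-g|^2+\tau^2\big).
\]
\end{lemma}

\begin{proof}
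The function $G$ is smooth near the compact set $\mathcal Y$ and grows at most linearly. Hence, for all $a$,
\[
|G(a)-G(b)|\le C|g|,\qquad|G(a)-G(b)-\nabla^2W(b)g|\le C|g|^2,
\]
and the same bounds hold with $b_+$ in place of $a$. Expanding the definitions, we obtain
\begin{multline*}
W(a_+|b_+)-W(a|b)-\big(G(a)-G(b)\big)\cdot(g_+-g)\\
=\Big[\big(G(a)-G(b)\big)\cdot(b_+-b)-\big(G(b_+)-G(b)\big)\cdot g\Big]\\
-\big(G(b_+)-G(b)\big)\cdot(g_+-g)+W(a_+|a)-W(b_+|b).
\end{multline*}
The Hessian of $W$ is symmetric, so the leading terms in the square bracket cancel, and the bracket is at most $C(\tau|g|^2+\tau^2|g|)$. The next term is at most $C\tau|g_+-g|$. By (H3), we have $W(a_+|a)\le C(|g_+-g|^2+\tau^2)$ and $W(b_+|b)\ge0$. Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda\ge\lambda_0$ be a constant to be fixed below, and put
\[
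\eps_n=\lambda h\,\mathrm e^{\lambda t_n},\qquad e^n=X^n-Y(\cdot,t_n).
\]
We work under the conditions
\begin{equation}\label{eq:standing}
\tau\le h\le c_1,\qquad\tau\eps_nh^{-2}\le c_1,\qquad\eps_n\le\min(d_0,h^{2/3},\lambda^{-2}),\qquad\eps_0^2\le h
\end{equation}
for all $t_n\le T$. Here, $c_1>0$ is a small constant that is determined below and does not depend on $\lambda$. Once $\lambda$ is fixed, these conditions follow from $\tau\le c_0h$ and $h\le h_0$ for suitable $c_0$ and $h_0$. They imply
\[
0\le\eps_n-\eps_{n-1}\le\lambda\tau\eps_n\le\tau\eps_n^{1/2}.
\]

If $(t_n,\eps_n,e^n)$ is admissible, let $\tilde v^n$ be its comparison field, and put $V^{n+1}=\Pi\tilde v^n$. The index is shifted because $u^{n+1}$ is computed from $X^n$. We set $V^0=V^1$ and $w^n=u^n-V^n$. All the fields $u^n$ and $V^n$ have the same mean, so $w^n\in\Vh$. Define
\[
\E^n=\frac\rho2\|w^n\|_h^2+\mathcal H^n,\qquad\mathcal H^n=\int_\Sp W\big((X^n)'\,\big|\,Y'(t_n)\big)\dd s+\frac12\|e^n\|_{L^2}^2 .
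\]
By (H3), we have $\E^n\ge c_W\|e^n\|_{H^1}^2$. We prove by induction that
\begin{equation}\label{eq:ind}
\E^n\le c_W\vartheta\,\eps_n .
\end{equation}
This bound makes the $n$-th triple admissible, so that $V^{n+1}$ and $\E^{n+1}$ are defined.

Initially, $\|e^0\|_{H^1}\le Ck\le Ch$, so $(0,\eps_0,e^0)$ is admissible if $c_1$ is small. Theorem~\ref{thm:shape}(a) gives $\|w^0\|_h\le C\eps_0$. Hence, $\E^0\le C\eps_0^2\le Ch$, and \eqref{eq:ind} holds for $n=0$ if $\lambda$ is large.

Now assume \eqref{eq:ind} for the indices $0,\dots,n$, and let $t_{n+1}\le T$. We abbreviate $w=w^{n+1}$, $\eps=\eps_n$ and $\J=\J_{X^n}$.

\emph{The string.} The last equation of \eqref{eq:scheme} gives
\[
e^{n+1}-e^n=\tau\J w+\tau\mathsf r,\qquad\mathsf r=\J V^{n+1}-\frac{Y(t_{n+1})-Y(t_n)}\tau .
\]
By \eqref{eq:kin} and $\tau\le\eps$, we have $\|\mathsf r\|_{H^1}\le C\eps^{1/2}$. With \eqref{eq:trace}, it follows that
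\begin{equation}\label{eq:incr}
\begin{aligned}
\|e^{n+1}-e^n\|_{L^2}&\le C\tau\big(\en w+\eps^{1/2}\big),\\
\|(e^{n+1}-e^n)'\|_{L^2}&\le C\tau\eps^{1/2}\big(h^{-1}\en w+1\big).
\end{aligned}
\end{equation}
The same bounds hold for the preceding step if $n\ge1$. Let
\[
\mathcal C=\int_\Sp\Big(G\big((X^n)'\big)-G\big(Y'(t_n)\big)\Big)\cdot(\J w)'\dd s .
\]
We integrate Lemma~\ref{lem:elastic} over $\Sp$, expand $\|e^{n+1}\|_{L^2}^2$, and use \eqref{eq:incr} and $\|e^n\|_{H^1}^2\le\eps$. The part of the leading term that contains $\mathsf r$ is at most $C\tau\|e^n\|_{H^1}\|\mathsf r\|_{H^1}\le C\tau\eps$. We obtain
\begin{equation}\label{eq:string}
\mathcal H^{n+1}-\mathcal H^n\le\tau\,\mathcal C+C\tau\eps+C\tau\eps^{1/2}\en w+C\tau^2\eps h^{-2}\en w^2 .
\end{equation}

\emph{The fluid.} Let $\mathsf R$ be the residual of Theorem~\ref{thm:cons} for the $n$-th triple. We test \eqref{eq:weak} with $w$ and subtract $\mathsf R(w)$, using $\int F\cdot\J w\dd s=-\int G(Y')\cdot(\J w)'\dd s$. This gives
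\begin{multline}\label{eq:fluid}
\frac\rho2\big(\|w\|_h^2-\|w^n\|_h^2+\|w-w^n\|_h^2\big)+\nu\tau\en w^2+\tau\,\mathcal C\\
=-\tau\big(\mathsf R(w)+E_{\rm lag}+E_{\rm conv}+E_{\rm time}\big),
\end{multline}
where
\begin{align*}
E_{\rm lag}&=\rho\big(B(V^n,V^n)-B(V^{n+1},V^{n+1}),w\big)_h,\\
E_{\rm conv}&=\rho\big(B(w^n,V^n)+B(u^n,w^n),w\big)_h,\\
E_{\rm time}&=\rho\big(\tau^{-1}(V^{n+1}-V^n)-\Pi\partial_tv(t_n),w\big)_h .
\end{align*}
By Theorem~\ref{thm:shape}(a), the fields $V^n$ and $V^{n+1}$ and their difference quotients are uniformly bounded, and $\mathsf d=V^n-V^{n+1}$ satisfies $\|\mathsf d\|_\infty\le C\eps^{1/2}$. We write
\[
E_{\rm lag}=\rho\big(B(\mathsf d,V^n),w\big)_h-\rho\big(\mathsf d,B(V^{n+1},w)\big)_h .
\]
Then \eqref{eq:B}, \eqref{eq:poinc} and \eqref{eq:res} give
\begin{equation}\label{eq:E1}
|\mathsf R(w)|+|E_{\rm lag}|\le C\eps^{1/2}\en w .
\end{equation}

By \eqref{eq:ind}, we have $\rho\|w^n\|_h^2\le C\eps$. Since $\|w^n\|_\infty\le h^{-1}\|w^n\|_h$, it follows that $\rho\|u^n\|_\infty^2\le C\eps h^{-2}$. Skew-symmetry gives
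\[
(B(u^n,w^n),w)_h=(w-w^n,B(u^n,w))_h .
\]
Hence, by \eqref{eq:B} and Young's inequality,
\begin{equation}\label{eq:E2}
\tau|E_{\rm conv}|\le C\tau\eps^{1/2}\en w+\frac\rho4\|w-w^n\|_h^2+C\tau^2\eps h^{-2}\en w^2 .
\end{equation}

For $E_{\rm time}$, let first $n\ge1$. The difference $\tau^{-1}(v(t_n)-v(t_{n-1}))-\partial_tv(t_n)$ is bounded, and it is $O(\tau)$ outside a strip of width $C\tau$ around $\Gamma(t_n)$. Its $L^2$ norm is therefore at most $C\tau^{1/2}\le C\eps^{1/2}$. We apply Theorem~\ref{thm:time} to the triples with the indices $n-1$ and $n$. By Lemma~\ref{lem:grid}(a) and (c), with a summation by parts for $\zeta_1$,
\[
\big|(\Pi\nabla^\perp\zeta_1,w)_h\big|\le C\tau\eps^{1/2}\en w,\qquad\big|(\Pi\nabla^\perp\zeta_2,w)_h\big|\le C\|e^n-e^{n-1}\|_{L^2}\|w\|_h .
\]
With \eqref{eq:incr} for the preceding step, we obtain
\[
|E_{\rm time}|\le C\eps^{1/2}\en w+C\rho\,\en{w^n}\,\|w\|_h .
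\]
Since $\rho\|w\|_h^2\le C\eps+2\rho\|w-w^n\|_h^2$, Young's inequality gives
\begin{equation}\label{eq:E3}
\tau|E_{\rm time}|\le C\tau\eps^{1/2}\en w+\frac{\nu\tau}4\en{w^n}^2+C\tau\eps+C\tau\rho\|w-w^n\|_h^2\qquad(n\ge1).
\end{equation}
For $n=0$, we have $V^1=V^0$, and we only use $|E_{\rm time}|\le C\en w$.

\emph{Closing the induction.} We add \eqref{eq:string} and \eqref{eq:fluid}. The coupling term $\mathcal C$ cancels. We insert \eqref{eq:E1}--\eqref{eq:E3}, and we fix $c_1$ so small that, by \eqref{eq:standing}, the terms
\[
C\tau^2\eps h^{-2}\en w^2\qquad\text{and}\qquad\big(\tfrac14+C\tau\big)\rho\|w-w^n\|_h^2
\]
are at most $\frac14\nu\tau\en w^2$ and $\frac\rho2\|w-w^n\|_h^2$, respectively. Applying Young's inequality to the terms that are linear in $\en w$, we arrive at
\[
\E^{n+1}-\E^n+\frac{\nu\tau}2\en{w^{n+1}}^2\le
\begin{cases}
C\tau\eps_n+\frac14\nu\tau\en{w^n}^2,&n\ge1,\\
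C\tau,&n=0 .
\end{cases}
\]
The same inequality holds for all earlier steps. We sum these inequalities and use
\[
\E^0+\tau\le Ch\le\frac{C\eps_{n+1}}\lambda,\qquad\tau\sum_{l=0}^n\eps_l\le\int_0^{t_{n+1}}\lambda h\,\mathrm e^{\lambda t}\dd t\le\frac{\eps_{n+1}}\lambda .
\]
The result is
\begin{equation}\label{eq:final}
\E^{n+1}+\frac{\nu\tau}4\sum_{l=1}^{n+1}\en{w^l}^2\le\frac{C_*}\lambda\,\eps_{n+1},
\end{equation}
where $C_*$ does not depend on $\lambda$. We fix $\lambda\ge C_*/(c_W\vartheta)$, large enough also for the initial step, and then we choose $c_0$ and $h_0$ so that \eqref{eq:standing} holds. Now \eqref{eq:final} gives \eqref{eq:ind} for $n+1$.

Thus, \eqref{eq:ind} and \eqref{eq:final} hold up to the time $T$, and $\eps_n\le\lambda\mathrm e^{\lambda T}h$. By Theorem~\ref{thm:shape}(a) and the Lipschitz continuity of $v$ in space and time, we have $\|V^n-v(t_n)\|_\infty\le C\eps_n^{1/2}$. The first estimate of the theorem now follows from \eqref{eq:ind}, and the second from \eqref{eq:final} and \eqref{eq:poinc}.
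\end{proof}

\section*{Use of Generative-AI Tools Declaration}
This paper was written by Claude, an AI system developed by Anthropic. Its proofs have not been formally verified.

\end{document}
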